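\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cc}{\mathbf c}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Effective pressure interface law between an unconfined fluid and an arbitrary or random porous medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Stokes flow through an unconfined region and an adjacent porous body, in any dimension $d\ge2$ and with a curved interface. Marciniak-Czochra and Mikeli\'c [Multiscale Model.\ Simul.\ 10 (2012), 285--305] proved that at the flat surface of a periodic bed the effective pressure has a jump proportional to the shear stress. We prove that this law needs neither periodicity nor any statistical hypothesis. For every family of media with uniformly connected pores of size $\ep$, the pore pressure is uniformly bounded. Along a subsequence the flow obeys Darcy's law, the pressure jump law and the slip law of Beavers, Joseph and Saffman. The vector which gives the pressure jump also gives the tangential velocity in forced infiltration. For stationary random media, ergodic along the interface, the coefficients are deterministic and no subsequence is needed. No rate of mixing is assumed. The main tool is a maximum principle for the pore pressure which is uniform in $\ep$.
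\end{abstract}

\section{Introduction}

A slow viscous flow past a permeable body is described by two different models. Outside the body one uses the Stokes system
\[ -\Delta u+\nabla p=f,\qquad \dv u=0, \]
and inside it Darcy's law
\[ u^D=\ep^2K(f-\nabla P),\qquad \dv u^D=0, \]
where $\ep$ is the pore size. Conservation of mass does not suffice to couple them. Beavers and Joseph \cite{BJ} observed a slip velocity proportional to the shear stress, and Saffman \cite{Saf} put their law in its usual form. For the pressure, Ene and Sanchez-Palencia \cite{ESP} proposed continuity.

Homogenization makes it possible to test such proposals. J\"ager and Mikeli\'c \cite{JM96,JM00} derived the slip law from the pore scale. The computations in \cite{JMN} indicated that the pressure is in general discontinuous, and Marciniak-Czochra and Mikeli\'c \cite{MCM} proved the corresponding law. On the interface $\{x_2=0\}$ the two laws read
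\begin{equation}\label{old}
u_1=-\ep C_1^{bl}\,\partial_2u_1,\qquad P=p+C_\omega^{bl}\,\partial_2u_1 .
\end{equation}
The jump was confirmed by direct simulation in \cite{CGMM13}. Forced infiltration was treated in \cite{CGMM15}, and arbitrary flow directions and higher order terms in \cite{ER21,ER25}. In all these derivations the solid is periodic and the interface is flat and aligned with the lattice. Curved interfaces are considered in \cite{Dob}, through a change of coordinates which leads back to periodic homogenization.

Natural porous media are not periodic, so one would like to know whether (\ref{old}) belongs to porous media or only to lattices. Darcy's law was extended to random media by Beliaev and Kozlov \cite{BK}. Slip laws over random impermeable walls were obtained in \cite{BGV,GV,HLZ}, but there is no pore pressure in that problem. We know of no published derivation of the pressure law without periodicity.

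The first obstacle is to bound the pressure. The shear acts on the porous medium as a surface force, and the energy method only shows that the pore pressure is $O(\ep^{-1/2})$. In \cite{MCM} this is overcome by subtracting an exponentially decaying boundary layer. Without periodicity such decay cannot be expected, because a fluctuation of wavelength $\ell$ along the interface penetrates to depth $\ell$.

In this paper we assume only that the pores have size $\ep$ and are uniformly connected. We prove the following.
\begin{enumerate}
\item The pore pressure, averaged over one pore, satisfies a maximum principle uniformly in $\ep$ (Theorem \ref{TMP}). As a result the stress is bounded in every pore, up to the interface (Theorem \ref{T1}).
\item Every limit of such media obeys a pressure jump law and a slip law of the form (\ref{old}), with local coefficients independent of the flow. The same coefficients determine the interface law for forced infiltration (Theorem \ref{T2}). Hence no other law can arise at these orders, whatever the arrangement of the grains.
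\item For stationary random media which are ergodic along the interface, the jump coefficient is a deterministic function of the normal (Theorem \ref{T3}).
\end{enumerate}

The maximum principle rests on one observation. Every large-scale limit of a porous medium is a \emph{scalar} elliptic equation with measurable coefficients, so the De Giorgi--Nash--Moser theory applies to it. To obtain the limits we adapt the H-convergence method of Murat and Tartar \cite{MT}. To transfer regularity back to the pore scale we use the compactness method of Avellaneda and Lin \cite{AL}. That method was applied to periodic porous media by Shen \cite{Shen}, and large-scale regularity near rough walls is studied in \cite{HPZ}. For random media we need in addition an estimate of Rellich type, which we deduce from stationarity alone. It is an averaged counterpart of the use of translations by Kenig and Shen \cite{KS} for periodic elliptic equations. For boundary layers of elliptic equations under quantitative mixing assumptions we refer to \cite{FKS,BFJR}.

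Our convergence results are qualitative, and we do not determine which coefficients can be realized. We also assume that the porous body does not touch the outer wall.

Section \ref{S2} contains the setting and the theorems. Section \ref{S3} treats arbitrary media and Section \ref{S4} random ones. Appendix 1 states the classical results that we use. Appendix 2 constructs the permeability and Navier's boundary layer of a random medium.

\section{Statement of the problem and of the results}\label{S2}

\subsection{Definition of the geometry}

Let $d\ge2$ and let $\Omega_2\Subset\Omega\subset\R^d$ be bounded $C^\infty$ domains such that $\Omega_1=\Omega\setminus\overline\Omega_2$ is connected. The porous body is $\Omega_2$ and the interface is $\Sigma=\partial\Omega_2$. The unit normal $\nu$ points into $\Omega_1$. We fix a number $\Lambda\ge4$.

\begin{definition}\label{adm}
Let $G\subset\R^d$ be open, let $S\subset\overline G$ be closed, and set $F=\R^d\setminus S$. The pair $(S,G)$ is an \emph{$\ep$-medium} if the following conditions hold.
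\begin{itemize}
\item[(H1)] $|S\cap B_\ep(x)|\ge\ep^d/\Lambda$ for $x\in G$, and $|F\cap B_\ep(x)|\ge\ep^d/\Lambda$ for $x\in\R^d$.
\item[(H2)] For $x\in\R^d$, each $q\in L^2(F\cap B_{3\ep}(x))$ of mean zero, extended by zero, is the divergence of some $\varphi\in H^1_0(F\cap B_{\Lambda\ep}(x))^d$ with $\|\nabla\varphi\|_{L^2}\le\Lambda\|q\|_{L^2}$.
\end{itemize}
\end{definition}

Here $S$ is the solid and $F$ the fluid. Condition (H1) says that the pore size is $\ep$, and (H2) that neighbouring pores communicate. By \cite{ADM}, (H2) holds for large $\Lambda$ if a John domain with a fixed constant lies between $F\cap B_{3\ep}(x)$ and $F\cap B_{\Lambda\ep}(x)$. The solid may be connected and need not be smooth.

For each small $\ep$ we are given an $\ep$-medium $(S^\ep,\Omega_2)$. No relation between different values of $\ep$ is assumed. We set $\Omega^\ep=\Omega\setminus S^\ep$ and $\Omega_2^\ep=\Omega_2\setminus S^\ep$.

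We write $\|\cdot\|_V$ for the norm of $L^2(V)$. Velocities are extended by zero to the solid. Integrals containing a microscopic pressure are taken over the fluid part only. Whenever $\partial G$ enters a statement, it is smooth and satisfies the interior and exterior ball conditions with some radius $\rho\le\infty$. We then put $R_0=\rho/100$ and assume $\ep\le R_0$. For $G=\Omega_2$ we take $\rho<\dist(\Sigma,\partial\Omega)$.

Condition (H1), Poincar\'e's inequality and the trace theorem give the following lemma.

\begin{lemma}\label{Poin}
If $x\in\overline G$ and $u\in H^1(B_\ep(x))$ vanishes a.e.\ on $S$, then
\[ \|u\|_{B_\ep(x)}+\ep^{1/2}\|u\|_{\partial G\cap B_\ep(x)}\le C\ep\|\nabla u\|_{B_\ep(x)} . \]
Consequently $\|u\|_G+\ep^{1/2}\|u\|_{\partial G}\le C\ep\|\nabla u\|_{\R^d}$ for $u\in H^1_0(F)$. The bounds for the volume norms hold for every open set $G$.
\end{lemma}

\subsection{The microscopic equations}

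Fix a ball $B_*\Subset\Omega_1$. The flow is the weak solution $(v^\ep,p^\ep)\in H^1_0(\Omega^\ep)^d\times L^2(\Omega^\ep)$ of
\begin{equation}\label{micro}
-\Delta v^\ep+\nabla p^\ep=f,\qquad \dv v^\ep=0\quad\text{in }\Omega^\ep,\qquad \int_{B_*}p^\ep=0 .
\end{equation}
The set $\Omega^\ep$ is covered by $\Omega_1$ and finitely many sets $F\cap B_{3\ep}(x)$, $x\in\overline\Omega_2$, which are linked by overlaps of positive measure. By (H2), the divergence therefore maps $H^1_0(\Omega^\ep)^d$ onto the $L^2$ functions of mean zero. Hence (\ref{micro}) has a unique solution.

\subsection{Main results}

Let $f\in C^\infty(\overline\Omega)^d$. Denote by $(v^0,p^0)$ the flow past the impermeable body,
\begin{equation}\label{v0}
-\Delta v^0+\nabla p^0=f,\quad \dv v^0=0\ \text{ in }\Omega_1,\quad v^0=0\ \text{ on }\partial\Omega_1,\quad \int_{B_*}p^0=0 .
\end{equation}
Its shear $\sigma=\partial_\nu v^0|_\Sigma$ is a smooth tangential field.

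\begin{theorem}\label{T1}
There are $C$ and $\ep_0>0$, depending only on $\Lambda$, $f$ and the macroscopic geometry, such that
\[ \int_{B_\ep(x)\cap\Omega^\ep}\big(|\nabla v^\ep|^2+|p^\ep|^2\big)\le C\ep^d\qquad\text{for all }x\in\overline\Omega_2,\ \ep\le\ep_0 . \]
In particular $\|p^\ep\|_{\Omega_2^\ep}\le C$.
\end{theorem}

For a measurable, symmetric, uniformly elliptic matrix field $K$ on $\Omega_2$, let $\mu$ be the elliptic measure of $\dv(K\nabla\,\cdot)$ on $\Sigma$ (see Appendix 1). If $K$ is constant, $\mu$ has the same null sets as the surface measure $dS$. In general it may be singular \cite{CFK}, and boundary values have to be prescribed $\mu$-almost everywhere.

\begin{theorem}\label{T2}
Every sequence $\ep\to0$ has a subsequence for which there exist
\begin{itemize}
\item a symmetric, uniformly elliptic permeability $K\in L^\infty(\Omega_2)^{d\times d}$,
\item a jump vector $\cc\in L^\infty(\Sigma,\mu)^d$ with $\cc\cdot\nu=0$,
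\item a symmetric, nonnegative slip tensor $M\in L^\infty(\Sigma,dS)^{d\times d}$ with $M\nu=0$,
\end{itemize}
such that the following statements hold along the subsequence.

\emph{(a) Pressure jump.} For every $f\in C^\infty(\overline\Omega)^d$,
\begin{equation}\label{convP}
\begin{gathered}
\|p^\ep-p^0\|_{\Omega_1}+\|p^\ep-P\|_{\Omega_2^\ep}\to0,\\
\ep^{-2}v^\ep\rightharpoonup K(f-\nabla P)\quad\text{in }L^2_{loc}(\Omega_2)^d .
\end{gathered}
\end{equation}
Here $P\in L^\infty(\Omega_2)\cap H^1_{loc}(\Omega_2)$ is the unique solution of
\begin{equation}\label{jump}
\dv\big(K(f-\nabla P)\big)=0\ \text{ in }\Omega_2,\qquad P=p^0+\cc\cdot\sigma\ \text{ on }\Sigma,
\end{equation}
the boundary values being nontangential limits $\mu$-a.e.

\emph{(b) Slip.} For every $f\in C^\infty(\overline\Omega)^d$,
\begin{equation}\label{slip}
\ep^{-1}v^\ep\rightharpoonup M\sigma\ \text{ in }L^2(\Sigma)^d,\qquad \|v^\ep-v^0-\ep z\|_{\Omega_1}=o(\ep),
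\end{equation}
where $z$ is the unforced Stokes flow in $\Omega_1$ equal to $M\sigma$ on $\Sigma$ and to $0$ on $\partial\Omega$.

\emph{(c) Infiltration.} Let $f=\ep^{-2}g$, where $g\in L^2(\Omega)^d$ has compact support in $\Omega_2$. Let $Q\in H^1_0(\Omega_2)$ be such that $W=K(g-\nabla Q)$ is divergence free. Then $\|\ep^2p^\ep-Q\|_{\Omega_2^\ep}\to0$ and $v^\ep\rightharpoonup W$ in $L^2(\Omega_2)^d$. The normal trace $m=W\cdot\nu$ is a measure with bounded density with respect to $\mu$. The traces of $v^\ep$ are bounded in $L^1(\Sigma)^d$, and
\begin{equation}\label{infil}
v^\ep\,dS\rightharpoonup(\nu-\cc)\,m\qquad\text{weakly as measures on }\Sigma .
\end{equation}
In $\Omega_1$, $v^\ep$ converges locally uniformly to the unforced Stokes flow with these data on $\Sigma$ and zero data on $\partial\Omega$.
\end{theorem}

\begin{remark}
In terms of an effective flow $(u,p)$ in $\Omega_1$, the three laws read
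\[ u_{\rm tan}=\ep M\sigma-(u\cdot\nu)\,\cc,\qquad P-p=\cc\cdot\sigma . \]
The appearance of $\cc$ in both is a reciprocity relation. It implies that the pressure jump dissipates no energy, since $\sigma\cdot u_{\rm tan}+(P-p)\,u\cdot\nu=\ep M\sigma\cdot\sigma$. Subsequences cannot be avoided in Theorem \ref{T2}, because one may interlace two different periodic families.
\end{remark}

We turn to random media. Let $\mathcal S$ be a random, locally finite family of compact sets of diameter at most $1$, called grains. We assume that its law is invariant under translations of $\R^d$. Let $S[G]$ be the union of the grains contained in $G$, and set $S^\ep=\ep S[\ep^{-1}\Omega_2]$. We make two assumptions.
\begin{itemize}
\item[(R1)] There is $\rho_*$ such that, for every realization, $(S[G],G)$ is a $1$-medium when $G=\R^d$ and when $G$ is smooth and satisfies the two ball conditions with radius $\rho_*$.
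\item[(R2)] For $dS$-a.e.\ $x\in\Sigma$ the direction $\nu(x)$ is \emph{ergodic}, that is, the translations orthogonal to it act ergodically.
\end{itemize}

For example, (R1) holds for balls with radii in $[r_0,1/10]$ and mutual distances at least $r_0$, if every ball of radius $1/10$ meets a grain. To verify (H2), one solves the divergence equation in $B_3(x)$ and corrects the solution in disjoint collars around the grains, as in \cite{Tar}.

Condition (R2) holds for every $\Sigma$ if the law is mixing. It holds for every ergodic law if the level sets of $\nu$ have zero area. Indeed, a non-ergodic direction spans a punctured line charged by the spectral measure of the action, and there are at most countably many such lines.

\begin{theorem}\label{T3}
Assume (R1) and (R2). There are a constant matrix $K$ and bounded functions $\bar\cc$ and $\bar M$ of the ergodic direction, depending only on the law of $\mathcal S$, such that the convergences in Theorem \ref{T2} hold in probability as $\ep\to0$, with
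\[ \cc(x)=\bar\cc(\nu(x)),\qquad M(x)=\bar M(\nu(x)) . \]
More precisely, every sequence $\ep\to0$ has a deterministic subsequence along which they hold almost surely. Let $(\beta^{bl},\omega^{bl})$ be the boundary layer (\ref{bl}) for the direction $\nu$ and a force $\xi\perp\nu$. Then $\bar\cc(\nu)\cdot\xi$ is the limit in probability of the local averages of $\omega^{bl}$ deep in the medium, and $\bar M(\nu)\xi$ is the mean of $\beta^{bl}$ on the interface.
\end{theorem}

For the periodic bed of \cite{MCM}, these two formulas give the constants $C^{bl}_\omega$ and $-C_1^{bl}$ of (\ref{old}).

\section{Interface laws for an arbitrary porous medium}\label{S3}

It is convenient to use the scaling of Darcy's law. Given an $\ep$-medium and an open set $V$, we consider
\begin{equation}\label{mom}
-\ep^2\Delta u+\nabla p=g+\tau\,dS\qquad\text{in }V .
\end{equation}
This means that $u\in H^1$ and $p\in L^2$ on bounded parts of $V$, that $\eta u\in H^1_0(F)^d$ for $\eta\in C_c^\infty(V)$, and that
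\[ \ep^2\int\nabla u:\nabla\varphi-\int p\dv\varphi=\int g\cdot\varphi+\int_{\partial G}\tau\cdot\varphi\,dS\qquad\forall\varphi\in C_c^\infty(V\cap F)^d . \]
We call $(u,p)$ a \emph{homogeneous solution} if $g=0$, $\tau=0$ and $\dv u=0$. In that case $(ru(r\,\cdot),p(r\,\cdot))$ is a homogeneous solution for the $(\ep/r)$-medium $(S/r,G/r)$.

\subsection{The impermeable interface approximation}

Let $g\in L^2(\Omega_2)^d$, extended by zero, and let $\tau\in L^\infty(\Sigma)^d$. Denote by $(u^\ep[g],q^\ep[g])$ and $(\beta^\ep[\tau],\omega^\ep[\tau])$ the solutions of (\ref{mom}) in $\Omega$ with right-hand sides $g$ and $\tau\,dS$ respectively. The velocities are divergence free and belong to $H^1_0(\Omega^\ep)^d$. The pressures have mean zero on $B_*$. Lemma \ref{Poin} gives
\begin{equation}\label{energy}
\ep\|\nabla u^\ep[g]\|_\Omega\le C\|g\|_{\Omega_2},\qquad \ep\|\nabla\beta^\ep[\tau]\|_\Omega\le C\ep^{-1/2}\|\tau\|_\Sigma .
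\end{equation}
The pressure estimate (A2) of Appendix 1, applied in $\Omega_1$, then yields
\begin{equation}\label{freep}
\|q^\ep[g]\|_{\Omega_1}\le C\ep\|g\|_{\Omega_2},\qquad \|\omega^\ep[\tau]\|_{\Omega_1}\le C\ep^{1/2}\|\tau\|_\Sigma .
\end{equation}
Extend $v^0$ by zero and let $\tilde p^0\in C^\infty(\overline\Omega)$ extend $p^0$. Integration by parts in $\Omega_1$ and $\Omega_2$ shows that, with $g=(f-\nabla\tilde p^0)|_{\Omega_2}$,
\begin{equation}\label{split}
v^\ep=v^0+\ep^2\big(u^\ep[g]+\beta^\ep[\sigma]\big),\qquad p^\ep=\tilde p^0+q^\ep[g]+\omega^\ep[\sigma] .
\end{equation}
The difficult term is $\omega^\ep[\sigma]$ in $\Omega_2$, because the second bound in (\ref{energy}) blows up.

\subsection{Darcy's law and decay of the energy}

In this subsection and the next, the constants depend only on $d$ and $\Lambda$. Fix a radial $\kappa\in C_c^\infty(B_2)$ with $\kappa\ge0$ and $\kappa=1$ on $B_1$. The \emph{averaged pressure} is
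\[ \av p(x)=\int_F\kappa\Big(\frac{x-y}\ep\Big)p(y)\,dy\Big/\int_F\kappa\Big(\frac{x-y}\ep\Big)dy . \]

\begin{lemma}\label{locp}
If (\ref{mom}) holds in $B'=B_{\Lambda\ep}(x)$, then
\begin{multline}\label{P1}
\|p-\av p\|_{B_\ep(x)}+\ep^{1+d/2}\sup_{B_\ep(x)}|\nabla\av p|\\
\le C\big(\ep^2\|\nabla u\|_{B'}+\ep\|g\|_{B'}+\ep^{1/2}\|\tau\|_{\partial G\cap B'}\big).
\end{multline}
If (\ref{mom}) holds with $\tau=0$ in a set $V$ containing the $\Lambda\ep$-neighbourhood of $V'$, then
\begin{equation}\label{P2}
\ep^{-1}\|p-\av p\|_{V'}+\|\nabla\av p\|_{V'}\le C\big(\ep\|\nabla u\|_V+\|g\|_V\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar p$ be the mean of $p$ over $F\cap B_{3\ep}(x)$. Testing with the field given by (H2) for $q=p-\bar p$ bounds $\|p-\bar p\|_{B_{3\ep}(x)}$ by the right-hand side of (\ref{P1}). By (H1), on $B_\ep(x)$ we have $|\av p-\bar p|+\ep|\nabla\av p|\le C\ep^{-d/2}\|p-\bar p\|_{B_{3\ep}(x)}$. This proves (\ref{P1}), and (\ref{P2}) follows by covering.
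\end{proof}

Note that the lemma does not require $\dv u=0$.

Let $(S_n,G_n)$ be $\ep_n$-media with $\ep_n\to0$. Let $O$ be a bounded open set, each compact subset of which lies in $G_n$ for large $n$. A \emph{bounded sequence} in an open set $V\subset O$ is a sequence $(u_n,p_n)$ which satisfies (\ref{mom}) in each $V'\Subset V$ for large $n$, with $\tau=0$ and a fixed $g\in L^2(V)^d$, and for which $\ep_n\nabla u_n$, $\dv u_n$ and $p_n$ are bounded in $L^2_{loc}(V)$. By Lemmas \ref{Poin} and \ref{locp}, along a subsequence and for all $V'\Subset V$,
\begin{equation}\label{lim}
u_n\rightharpoonup U\ \text{in }L^2(V')^d,\qquad \av{p_n}\rightharpoonup P\ \text{in }H^1(V'),\qquad \|p_n-P\|_{V'}\to0 .
\end{equation}

\begin{proposition}\label{Darcy}
There are a subsequence of the media and a symmetric measurable matrix field $K$ on $O$, with $C^{-1}I\le K\le CI$, such that every limit (\ref{lim}) of a bounded sequence, taken along any further subsequence, satisfies $U=K(g-\nabla P)$.
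\end{proposition}

\begin{proof}
Write $\Xi=g-\nabla P$. Let $(u_n',p_n')$ be a second bounded sequence, with limits $U'$ and $\Xi'$. Test the first equation with $\eta u_n'$, where $\eta\in C_c^\infty(V)$. The strong convergence of $p_n$ gives
\begin{equation}\label{divcurl}
\lim\ \ep_n^2\int\eta\,\nabla u_n:\nabla u_n'=\int\eta\,g\cdot U'+\int P\dv(\eta U')=\int\eta\,\Xi\cdot U' .
\end{equation}
We claim that, almost everywhere,
\begin{equation}\label{ptw}
\Xi\cdot U'=\Xi'\cdot U,\qquad |U|^2+|\Xi|^2\le C\,\Xi\cdot U .
\end{equation}
The identity follows from the symmetry of the left-hand side of (\ref{divcurl}). The bound on $U$ follows from (\ref{divcurl}) and Lemma \ref{Poin} applied to $\eta u_n$. For $\xi\in\mathbb Q^d$, apply (\ref{P2}) on balls to $(u_n,p_n-\xi\cdot x)$, whose force is $g-\xi$. Passing to the limit and shrinking the balls, we find $|\nabla P-\xi|^2\le C(\Xi\cdot U+|g-\xi|^2)$ a.e. Letting $\xi\to g(x)$ gives the bound on $\Xi$.

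Next we construct enough bounded sequences. For $g\in L^2(O)^d$, let $u_n=T_ng$ be the element of $H^1_0(F_n\cap G_n\cap O)^d$ such that
\[ \ep_n^2\int\nabla u_n:\nabla\varphi+\int\dv u_n\,\dv\varphi=\int g\cdot\varphi \]
for all $\varphi$ in that space. Put $p_n=-\dv u_n$. By Lemma \ref{Poin} this is a bounded sequence, and the symmetric operators $T_n$ are uniformly bounded on $L^2(O)^d$. Pass to a subsequence such that $T_n\to T$ in the weak operator topology and $1_{F_n}\rightharpoonup\theta$. By (H1), $\theta$ is bounded below by a positive constant. The limits are determined by $U=Tg$ and $\theta P=-\dv U$.

If $Tg=0$, then $P=0$, and $\Xi=0$ by (\ref{ptw}), so $g=0$. Being symmetric and injective, $T$ has dense range. Let $(U_k,\Xi_k)$ be the limits for a dense sequence $(g_k)$. The vectors $U_k(x)$ span $\R^d$ for a.e.\ $x$, since otherwise a nonzero field would be orthogonal to the range of $T$. Apply (\ref{ptw}) to rational linear combinations of the $g_k$. It shows that, for a.e.\ $x$, the assignment $\Xi_k(x)\mapsto U_k(x)$ extends to a symmetric linear bijection $K(x)$ of $\R^d$ with the stated bounds. It is measurable in $x$. For any other limit, $U\cdot\Xi_k=\Xi\cdot K\Xi_k$ for all $k$, so $U=K\Xi$.
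\end{proof}

Set $E(x,r)=\ep^2\|\nabla u\|^2_{B_r(x)}$.

\begin{lemma}\label{Cacc}
Let (\ref{mom}) hold in $B_{2r}=B_{2r}(x)$, with $g=0$ and $\dv u=0$. Assume one of the following:
\begin{itemize}
\item[(i)] $B_{2r}\subset G$, and $\bar p$ is any constant;
\item[(ii)] $x\in\partial G$, $r\le R_0$, and $\bar p$ is the mean of $p$ over $B_{r/4}(x+r\nu(x)/2)$.
\end{itemize}
Then
\[ E(x,r)\le Cr^{-2}\big(\ep^2\|u\|^2_{B_{2r}}+\|p-\bar p\|^2_{B_{2r}\cap G}\big)+C\ep^{-1}\|\tau\|^2_{\partial G\cap B_{2r}} . \]
\end{lemma}

\begin{proof}
We may assume $\bar p=0$. Let $r\le t<t'\le2r$, and let $\eta$ be a cut-off between $B_t$ and $B_{t'}$. Testing with $\eta^2u$ gives
\[ \ep^2\int|\nabla(\eta u)|^2=\ep^2\int|u|^2|\nabla\eta|^2+2\int p\,\eta u\cdot\nabla\eta+\int_{\partial G}\eta^2\tau\cdot u\,dS . \]
In the surface integral, and in the part of the pressure integral over $G$, we apply Lemma \ref{Poin} to $\eta u$ and absorb. This settles case (i). In case (ii), the set $B_{t'}\setminus\overline G$ contains no solid and is star-shaped with respect to $B_{r/4}(x+r\nu/2)$. Hence $\|p\|_{B_{t'}\setminus G}\le C\ep^2\|\nabla u\|_{B_{t'}}$ by (A2), and
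\[ E(x,t)\le\tfrac12E(x,t')+\frac C{(t'-t)^2}\big(\ep^2\|u\|_{B_{2r}}^2+\|p\|^2_{B_{2r}\cap G}\big)+\frac C\ep\|\tau\|^2_{\partial G\cap B_{2r}} . \]
Iteration along the radii $t_j=2r-(3/4)^jr$ removes the first term on the right.
\end{proof}

\begin{proposition}\label{decay}
There is $\alpha\in(0,1)$ with the following property. Let $(u,p)$ be a homogeneous solution in $B_R(x)$. Assume that $B_R(x)\subset G$, or that $x\in\overline G$ and $R\le R_0$. Then
\[ E(x,r)\le C(r/R)^{d-2+2\alpha}E(x,R)\qquad\text{for }\ep\le r\le R . \]
\end{proposition}

\begin{proof}
Let $2\alpha\in(0,1)$ be a De Giorgi exponent for the ellipticity bounds of Proposition \ref{Darcy}. Consider first the interior case $B_R(x)\subset G$ and the interface case $x\in\partial G$. We claim that there are $\lambda\in(0,1/8)$ and $\delta_0>0$ such that
\begin{equation}\label{step}
E(x,\lambda R)\le\lambda^{d-2+2\alpha}E(x,R)
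\end{equation}
if $\ep\le\delta_0R$ and, in the interface case, $R\le\delta_0R_0$.

Suppose that for a given $\lambda$ there is no such $\delta_0$. After rescaling we obtain $\ep_n\to0$ and homogeneous solutions in $B_1=B_1(0)$ with $E_n(0,1)=1$ which violate (\ref{step}). We pass to subsequences without mention.

In the interior case, subtract constants so that $\av{p_n}$ has mean zero on $B_{3/4}$. By (\ref{P2}) and Proposition \ref{Darcy}, the pressures converge to a solution of $\dv(K\nabla P)=0$ with $\|\nabla P\|_{B_{3/4}}\le C$. Thus $|P(y)-P(0)|\le C|y|^{2\alpha}$ on $B_{1/2}$. Also $\ep_nu_n\to0$ in $L^2(B_{1/2})$. Lemma \ref{Cacc}, with $\bar p=P(0)$, gives
\begin{equation}\label{limsup}
\limsup E_n(0,\lambda)\le C\lambda^{d-2+4\alpha}.
\end{equation}

In the interface case we rotate so that $G_n$ converges locally to $\{y_d<0\}$. We give $p_n$ mean zero on $B_{\lambda/4}(\lambda e_d/2)$. The fields $z_n=\ep_nu_n$ satisfy $\|\nabla z_n\|_{B_1}=1$ and $\|z_n\|_{G_n\cap B_{3/4}}\le C\ep_n$. They converge weakly in $H^1(B_{3/4})$, and strongly in $L^2$, to a field $z$ which vanishes in the lower half-ball and solves the Stokes system in the upper one. By boundary regularity, $|z(y)|\le C|y|$ on $B_{1/2}$.

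By (A2), $p_n/\ep_n$ is bounded in $L^2(B_{3/4}\setminus G_n)$. Estimate (\ref{P2}) holds across the interface. Hence $\|p_n-P\|_{B_{3/4}}\to0$, where $\|P\|_{H^1(B_{3/4})}\le C$ and $P=0$ in the upper half-ball. In the lower half-ball $\dv(K\nabla P)=0$ by Proposition \ref{Darcy}. The boundary H\"older estimate gives $|P(y)|\le C|y|^{2\alpha}$ on $B_{1/2}$. Lemma \ref{Cacc} again yields (\ref{limsup}).

The constant in (\ref{limsup}) does not depend on $\lambda$, so we have a contradiction for small $\lambda$. This proves (\ref{step}). Iterating it proves the proposition in the two cases, since the ranges of radii not covered by (\ref{step}) have bounded ratio. For a general $x\in G$, use the interior estimate up to the radius $\dist(x,\partial G)$. Beyond it, use the interface estimate at a nearest point of $\partial G$.
\end{proof}

\subsection{A maximum principle for the pore pressure}

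We measure the viscous stress and the total stress at the pore scale by
\[ s(x)=\ep^{2-d/2}\|\nabla u\|_{B_{\Lambda\ep}(x)},\qquad H(x)=|\av p(x)|+s(x) . \]
Both functions are continuous.

\begin{corollary}\label{inter}
Let $B_r=B_r(x)\subset G$ with $r\ge100\Lambda\ep$. Let $(u,p)$ be a homogeneous solution in $B_{r+\Lambda\ep}$, and put $H_r=\sup_{B_r}H$. Then
\begin{gather}
\|p\|_{B_{r/3}}+r\|u\|_{B_{r/3}}+r\ep\|\nabla u\|_{B_{r/3}}\le Cr^{d/2}H_r,\label{I1}\\
\sup_{B_{r/3}}s\le C(\ep/r)^\alpha H_r,\qquad [\av p]_{C^\alpha(B_{r/3})}\le Cr^{-\alpha}H_r .\label{I2}
\end{gather}
Moreover, there is $C_H$, and for each $\gamma>0$ there is $N(\gamma)$, such that if $r\ge N(\gamma)\ep$ and $\av p\ge0$ in $B_r$, then
\begin{equation}\label{Harn}
\sup_{B_{r/4}}H\le C_H\inf_{B_{r/4}}\av p+\gamma H_r .
\end{equation}
\end{corollary}

\begin{proof}
Normalize so that $r=1$ and $H_r=1$. Lemmas \ref{Poin} and \ref{locp} give $\ep\|u\|_{B_1}+\|p\|_{B_1}\le C$. By Lemma \ref{Cacc}, $E(x,1/2)\le C$, and (\ref{I1}) follows. Proposition \ref{decay} gives $E(y,t)\le Ct^{d-2+2\alpha}$ for $y\in B_{2/5}$ and $\ep\le t\le1/10$. The choice $t=\Lambda\ep$ bounds $s$. It also follows that $\|\nabla\av p\|^2_{B_t(y)}\le Ct^{d-2+2\alpha}$ for all $t\le1/20$. Here we use (\ref{P2}) for $t\ge\ep$ and (\ref{P1}) for $t<\ep$. Morrey's lemma completes (\ref{I2}).

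Let $C_H$ be the constant in Moser's Harnack inequality for the balls $B_{1/4}\subset B_{1/3}$. If (\ref{Harn}) failed for some $\gamma$, there would be counterexamples with $\ep_n\to0$. By (\ref{I1}), (\ref{I2}) and Proposition \ref{Darcy}, along a subsequence both $\av{p_n}$ and $H_n$ converge uniformly on $B_{1/3}$ to a nonnegative solution $P$ of $\dv(K\nabla P)=0$. Then $\sup_{B_{1/4}}P\ge C_H\inf_{B_{1/4}}P+\gamma$, which is impossible.
\end{proof}

Inequality (\ref{Harn}) has an error at every scale, and we have no rate for it. The next proof shows that these errors do not accumulate.

\begin{theorem}\label{TMP}
There is $L=L(d,\Lambda)$ with the following property. Let $(S,G)$ be an $\ep$-medium and let $O\subset G$ be any bounded open set. If $(u,p)$ is a homogeneous solution in the $\Lambda\ep$-neighbourhood of $O$, then
\[ \max_{\overline O}H\le2\max\{H(x):\ x\in\overline O,\ \dist(x,\partial O)\le L\ep\} . \]
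\end{theorem}

\begin{proof}
Normalize so that $\max_{\overline O}H=1$, and let $A$ be the maximum on the right. Choose $k\ge1$ with $C_H(8/9)^k\le1/4$. Put $\gamma=2^{-k}/4$ and $N=N(\gamma)$.

We first show that $\av p\le A+1/4$ in $\overline O$, if $L$ is large. Let $x_0$ be a maximum point of $\av p$ in $\overline O$. We may assume that $R=\dist(x_0,\partial O)>L\ep$. The homogeneous solution $(-u,\av p(x_0)-p)$ has averaged pressure $\pi=\av p(x_0)-\av p\ge0$, with $\pi(x_0)=0$. Its total stress is $\tilde H=\pi+s\le2$. Put $\ell(x)=R-|x-x_0|$. We claim that
\begin{equation}\label{weight}
\ell(x)^k\tilde H(x)\le2(2N\ep)^k\qquad\text{in }B_R(x_0).
\end{equation}
Let $x_1$ maximize the left-hand side. If (\ref{weight}) fails, then $\tilde H(x_1)>0$ and $r=\ell(x_1)/2>N\ep$. On $B_r(x_1)$ we have $\ell\ge\ell(x_1)/2$, hence $\tilde H\le2^k\tilde H(x_1)$. Moving from $x_1$ towards $x_0$ by at most $r/4$, we reach either $x_0$ or a point where $\ell=\frac98\ell(x_1)$. In both cases
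\[ \inf_{B_{r/4}(x_1)}\pi\le(8/9)^k\tilde H(x_1). \]
Now (\ref{Harn}) gives $\tilde H(x_1)\le(\frac14+\frac14)\tilde H(x_1)$, a contradiction. This proves (\ref{weight}).

Take the point $x$ with $\ell(x)=L\ep$ on the segment from $x_0$ to a nearest point of $\partial O$. Then $\av p(x)\le A$ and $\pi(x)\le2(2N/L)^k$. For large $L$ this gives $\av p(x_0)\le A+1/4$.

The same argument applies to $(-u,-p)$. At distance more than $L\ep$ from $\partial O$, (\ref{I2}) gives $s\le CL^{-\alpha}\le1/4$ for large $L$. Hence $1\le A+1/2$.
\end{proof}

\subsection{The uniform bound on the pressure}

Let $\delta(x)=\dist(x,\Sigma)$. From now on the constants may also depend on the macroscopic geometry.

\begin{proposition}\label{BLbound}
Let $|\tau|\le1$ on $\Sigma$, and let $H$ and $E$ refer to $(\beta,\omega)=(\beta^\ep[\tau],\omega^\ep[\tau])$. For small $\ep$,
\begin{gather}
H\le C\qquad\text{in }\Omega_2\cup\{\delta\le4\ep\},\label{B1}\\
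\ep|\beta|\le C,\quad \ep^2|\nabla\beta|+|\omega|\le C\ep/\delta\qquad\text{in }\Omega_1\cap\{\ep\le\delta\le R_0\},\label{B2}\\
E(x,r)\le Cr^{d-2}+C\ep^{-1}\|\tau\|^2_{\Sigma\cap B_{2r}(x)}\qquad\text{for }x\in\Sigma,\ 8\ep\le r\le R_0 .\label{B3}
\end{gather}
\end{proposition}

\begin{proof}
Put $L'=L+\Lambda$ and $T=1+\max\{s(x):\delta(x)\le L'\ep\}$. We first prove the estimates with constants depending on $T$, and then bound $T$.

\emph{The free fluid.} By Lemma \ref{Poin}, the quadratic means of $\ep\beta$ over $B_\ep(x)$ and over $\Sigma\cap B_\ep(x)$ are at most $CT$ for $x\in\Sigma$. The Poisson kernel bound (A1) gives $\ep|\beta|\le CT$ in $\Omega_1\cap\{\delta\ge\ep/2\}$. Interior estimates give $\ep^2|\nabla\beta|\le CT\ep/\delta$ and
\[ |\nabla\omega|=\ep^2|\Delta\beta|\le CT\ep/\delta^2 \]
where $\delta\ge\ep$, away from $\partial\Omega$. Starting from $B_*$ and integrating along the normals to $\Sigma$, we obtain (\ref{B2}) with the constant $CT$.

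\emph{The porous body.} We have just shown that $|\av\omega|\le CT$ on $\Omega_1\cap\{\delta=4\ep\}$. By (\ref{P1}), $|\nabla\av\omega|\le CT/\ep$ in the layer $\{\delta\le L'\ep\}$. So $H\le CT$ in this layer. Theorem \ref{TMP}, with $O=\Omega_2\cap\{\delta>\Lambda\ep\}$, gives (\ref{B1}) with the constant $CT$. Inserting these bounds in Lemma \ref{Cacc}(ii), we get
\begin{equation}\label{B3T}
E(x,r)\le CT^2r^{d-2}+C\ep^{-1}\|\tau\|^2_{\Sigma\cap B_{2r}(x)}\qquad\text{for }x\in\Sigma,\ 8\ep\le r\le R_0 .
\end{equation}

\emph{The bound on $T$.} Let $x\in\Sigma$ and $r=N\ep$ with $N\ge2L'$. Write $\beta=\beta'+\beta''$, where $\beta'=\beta^\ep[\tau1_{B_r(x)}]$. By (\ref{energy}), $\ep^2\|\nabla\beta'\|^2_\Omega\le CN^{d-1}\ep^{d-2}$. The remainder $\beta''$ is a homogeneous solution in $B_r(x)$. Proposition \ref{decay} and (\ref{B3T}) therefore give
\[ \ep^{2-d}E(x,2L'\ep)\le CN^{-2\alpha}T^2+CN^{d-1}. \]
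Each ball $B_{\Lambda\ep}(y)$ with $\delta(y)\le L'\ep$ lies in some $B_{2L'\ep}(x)$ with $x\in\Sigma$. Hence $T^2\le CN^{-2\alpha}T^2+CN^{d-1}$, with $C$ independent of $N$. Fix $N$ so that $CN^{-2\alpha}\le1/2$. Then $T\le C$ for $\ep\le R_0/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We use (\ref{split}). By (\ref{P1}) and (\ref{B1}), it remains to bound $H$ on $\overline\Omega_2$ for $(u,q)=(u^\ep[g],q^\ep[g])$, where $g$ is bounded. Let $x\in\overline\Omega_2$ and $\ep\le r\le R\le R_0$. Subtract $u^\ep[g1_{B_R(x)}]$ and use (\ref{energy}) and Proposition \ref{decay}. This gives
\[ E(x,r)\le C(r/R)^{d-2+2\alpha}E(x,R)+CR^d . \]
For a small fixed $\lambda$, the function $\phi(r)=r^{2-d-\alpha}E(x,r)$ thus satisfies $\phi(\lambda R)\le\phi(R)/2+C$. Since $\phi(R_0)\le C$, we get $E(x,r)\le Cr^{d-2+\alpha}$. In particular $s(x)\le C$.

By Lemma \ref{locp}, $\|\nabla\av q\|^2_{B_r(x)}\le Cr^{d-2+\alpha}$ for all $r\le R_0/2$. So the means of $\av q$ over $B_r(x)$ and $B_{r/2}(x)$ differ by at most $Cr^{\alpha/2}$. By (\ref{energy}), (\ref{freep}) and (\ref{P2}), $\av q$ is bounded in $H^1$ of the $R_0$-neighbourhood of $\Omega_2$. Summing over dyadic radii gives $|\av q(x)|\le C$.
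\end{proof}

\subsection{Justification of the pressure jump, slip and infiltration laws}\label{SJ}

\begin{proof}[Proof of Theorem \ref{T2}]
Take the subsequence and the matrix $K$ given by Proposition \ref{Darcy} with $O=\Omega_2$.

\emph{Step 1: body forces.} Let $g\in L^2(\Omega_2)^d$. By (\ref{energy}), (\ref{freep}) and (\ref{P2}), $\av{q^\ep[g]}$ is bounded in $H^1$ near $\overline\Omega_2$, and its limits vanish in $\Omega_1$. Proposition \ref{Darcy} gives
\begin{equation}\label{body}
\|q^\ep[g]-Q\|_{\Omega^\ep_2}\to0,\qquad u^\ep[g]\rightharpoonup K(g-\nabla Q)\ \text{ in }L^2(\Omega_2)^d,
\end{equation}
where $Q=Q[g]\in H^1_0(\Omega_2)$ solves $\dv(K(g-\nabla Q))=0$. If $g$ is bounded, $Q$ is continuous on $\overline\Omega_2$.

\emph{Step 2: surface forces.} Let $\tau\in C(\Sigma)^d$. By (\ref{B1}) and Corollary \ref{inter}, $(\beta^\ep[\tau],\omega^\ep[\tau])$ is a bounded sequence in $\Omega_2$, and the functions $\av{\omega^\ep[\tau]}$ are bounded and locally equicontinuous. The quadratic means of $\ep\beta^\ep[\tau]$ over the sets $\Sigma\cap B_\ep(x)$, $x\in\Sigma$, are at most $C\|\tau\|_\infty$. By separability there is one subsequence along which, for all $\tau\in C(\Sigma)^d$,
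\begin{equation}\label{surf}
\begin{gathered}
\av{\omega^\ep[\tau]}\to\Pi\tau\ \text{ locally uniformly in }\Omega_2,\qquad \|\omega^\ep[\tau]-\Pi\tau\|_{\Omega_2^\ep}\to0,\\
\beta^\ep[\tau]\rightharpoonup-K\nabla\Pi\tau\ \text{ in }L^2_{loc}(\Omega_2)^d,\qquad \ep\beta^\ep[\tau]\rightharpoonup\mathcal M\tau\ \text{ in }L^2(\Sigma)^d .
\end{gathered}
\end{equation}
The convergence in $L^2(\Omega_2^\ep)$ holds up to $\Sigma$ because of (\ref{B1}). The maps $\Pi$ and $\mathcal M$ are linear, and $\|\Pi\tau\|_\infty+\|\mathcal M\tau\|_\infty\le C\|\tau\|_\infty$. Since $\dv(K\nabla\Pi\tau)=0$, the function $\Pi\tau$ has a nontangential limit $\mathcal J\tau\in L^\infty(\Sigma,\mu)$ by (A4).

\emph{Step 3: locality.} Suppose that $\tau=0$ on $\Sigma\cap B_{2r}(x)$, where $x\in\Sigma$ and $r\le R_0$. By (\ref{B3}), $E(x,r)$ stays bounded as $\ep\to0$. Lemma \ref{Poin} gives $\|\ep\beta^\ep[\tau]\|_{\Sigma\cap B_{r/2}(x)}\le C\ep^{1/2}$, so $\mathcal M\tau=0$ there. By (\ref{P2}), $\av{\omega^\ep[\tau]}$ is bounded in $H^1(B_{r/2}(x))$, and by (\ref{B2}) it tends to zero in $\Omega_1$. So $\Pi\tau$ is of class $H^1$ near $x$, with zero trace. By the boundary H\"older estimate it vanishes continuously on $\Sigma\cap B_{r/2}(x)$. Thus $\mathcal J\tau$ and $\mathcal M\tau$ vanish outside $\supp\tau$.

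Put $a=(\mathcal Je_1,\dots,\mathcal Je_d)$. Let $\tau$ be arbitrary, and let $\eta$ be a cut-off between $B_r(x)$ and $B_{2r}(x)$. Then, $\mu$-a.e.\ on $\Sigma\cap B_r(x)$,
\[ |\mathcal J\tau-a\cdot\tau(x)|=\big|\mathcal J\big(\eta(\tau-\tau(x))\big)\big|\le C\sup_{\Sigma\cap B_{2r}(x)}|\tau-\tau(x)| . \]
Covering $\Sigma$ by such balls and letting $r\to0$, we find $\mathcal J\tau=a\cdot\tau$. In the same way $\mathcal M\tau=M\tau$ for a bounded matrix field $M$. It is symmetric and nonnegative, because
\[ \int_\Sigma\tau'\cdot\ep\beta^\ep[\tau]\,dS=\ep^3\int_\Omega\nabla\beta^\ep[\tau']:\nabla\beta^\ep[\tau] . \]
The divergence theorem gives $\beta^\ep[\nu]=0$ and $\omega^\ep[\nu]=-1_{\Omega_2}$. Hence $M\nu=0$ and $a\cdot\nu=-1$. We define the tangential field $\cc=a+\nu$.

\emph{Step 4: proof of (a) and (b).} By (\ref{freep}), (\ref{split}), (\ref{body}) and (\ref{surf}), the convergences (\ref{convP}) hold with $P=\tilde p^0+Q[f-\nabla\tilde p^0]+\Pi\sigma$. This function solves (\ref{jump}), since $a\cdot\sigma=\cc\cdot\sigma$. Uniqueness follows from (A4).

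On $\Sigma$ we have $\ep^{-1}v^\ep=\ep\beta^\ep[\sigma]+\ep u^\ep[g]$, and the last term is $O(\ep^{1/2})$ in $L^2(\Sigma)$. This gives the first part of (\ref{slip}). In $\Omega_1$, $\ep^{-1}(v^\ep-v^0)$ is the Poisson integral of this trace. The second part follows from the compactness in (A1).

\emph{Step 5: proof of (c).} Now $(v^\ep,\ep^2p^\ep)=(u^\ep[g],q^\ep[g])$, so the convergences in $\Omega_2$ are those in (\ref{body}). For a bounded Borel function $\phi$ on $\Sigma$, put $\hat\phi(x)=\int\phi\,d\mu^x$. Since $g$ has compact support, the inequalities of Caccioppoli and Harnack give $|\int Kg\cdot\nabla\hat\phi|\le C\|\phi\|_{L^1(\mu)}$. So there is a measure $m$, with bounded density with respect to $\mu$, such that
\[ \int_{\Omega_2}Kg\cdot\nabla\hat\phi=\int_\Sigma\phi\,dm . \]
For smooth $\phi$ we have $\int K\nabla Q\cdot\nabla\hat\phi=0$, and the left-hand side equals $\int W\cdot\nabla\hat\phi$. Thus $m=W\cdot\nu$.

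For $\tau\in C(\Sigma)^d$, the two weak formulations and (\ref{surf}) give
\begin{multline*}
\int_\Sigma\tau\cdot v^\ep\,dS=\ep^2\int\nabla\beta^\ep[\tau]:\nabla v^\ep=\int g\cdot\beta^\ep[\tau]\\
\longrightarrow-\int Kg\cdot\nabla\Pi\tau=-\int_\Sigma a\cdot\tau\,dm=\int_\Sigma(\nu-\cc)\cdot\tau\,dm .
\end{multline*}
This is (\ref{infil}). By (\ref{B1}) and (\ref{I1}), $|\int g\cdot\beta^\ep[\tau]|\le C\|\tau\|_\infty$ for small $\ep$, which is the bound in $L^1(\Sigma)$. The convergence in $\Omega_1$ follows from (A1).
\end{proof}

\section{The pressure jump law for a random porous medium}\label{S4}

We assume (R1) and (R2). Appendix 2 shows that the permeability $K$ is a deterministic constant. It also shows that, at the pore scale, $(\beta^\ep[\xi],\omega^\ep[\xi])$ is described by a stationary boundary layer in a half-space. Two things remain to be proved. The boundary layer pressure must stabilize at depth. Moreover, the rare places where the local description is poor must not influence the Darcy pressure. We obtain both from auxiliary flows whose flux through the interface does not concentrate on small sets.

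\subsection{An estimate of Rellich type}

In this subsection the solid is $\ep S[\R^d]$, and $F$ is its complement. Let $D=\{x_d<\psi(x')\}$ with $\psi\in C_c^\infty(\R^{d-1})$. Fix $\varrho\in C_c^\infty(D)$ with $\varrho\ge0$ and $\varrho\not\equiv0$.

\begin{proposition}\label{Rellich}
There is a unique $(w^\ep,\pi^\ep)\in H^1_0(F)^d\times L^2(F)$ such that
\begin{equation}\label{test}
\begin{gathered}
-\ep^2\Delta w^\ep+\nabla\pi^\ep=0\ \text{ in }F,\\
\dv w^\ep+\pi^\ep=\varrho\ \text{ in }F\cap D,\qquad \pi^\ep=0\ \text{ in }F\setminus D .
\end{gathered}
\end{equation}
It satisfies $\ep\|\nabla w^\ep\|_F+\|\pi^\ep\|_F\le C$ and, for all $h\ge\ep$,
\begin{equation}\label{ann}
\E\int_{\{|x_d-\psi(x')|<h\}}\big(h^{-2}|\pi^\ep|^2+|w^\ep|^2+\ep^2|\nabla w^\ep|^2\big)\le Ch .
\end{equation}
Almost surely $\av{\pi^\ep}\rightharpoonup Q$ in $H^1(\R^d)$. The limit is deterministic and smooth in $\overline D$, and $W=-K\nabla Q$ satisfies $W\cdot\nu>0$ on $\partial D$.
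\end{proposition}

\begin{proof}
For $q\in L^2(F)$ let $w[q]\in H^1_0(F)^d$ solve $-\ep^2\Delta w+\nabla q=0$. The scalar product
\[ (q,q')_*=\ep^2\int\nabla w[q]:\nabla w[q']+\int qq'=\int(\dv w[q]+q)\,q' \]
defines an equivalent norm on $L^2(F)$. Problem (\ref{test}) says that $\pi^\ep\in L^2(F\cap D)$ and that $(\pi^\ep,q)_*=\int\varrho q$ for all $q\in L^2(F\cap D)$. This gives existence and uniqueness. Put $\mathcal E(D,\varrho)=\|\pi^\ep\|_*^2$. This is a nonnegative quadratic form in $\varrho\in L^2(\R^d)$, bounded by $\|\varrho\|^2_{\R^d}$.

Let $D_h=D-he_d$ with $h\ge\ep$. If $q\in L^2(F\cap D)$, then $\av q$ vanishes at distance more than $2\ep$ from $D$. By (\ref{P2}) and Poincar\'e's inequality in the variable $x_d$,
\begin{equation}\label{layer}
\|q\|_{D\setminus D_h}\le Ch\|q\|_* .
\end{equation}
Let $\pi_h^\ep$ be the solution for $D_h$ with the same $\varrho$. It is the orthogonal projection of $\pi^\ep$ onto $L^2(F\cap D_h)$. Apply (\ref{layer}) to $q=\pi^\ep-\pi^\ep_h$:
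\[ \|\pi^\ep\|^2_{D\setminus D_h}\le Ch^2\|\pi^\ep-\pi_h^\ep\|_*^2=Ch^2\big(\mathcal E(D,\varrho)-\mathcal E(D_h,\varrho)\big). \]
By stationarity, moving the boundary is the same in law as moving the source:
\[ \E\,\mathcal E(D_h,\varrho)=\E\,\mathcal E\big(D,\varrho(\cdot-he_d)\big). \]
The right-hand side differs from $\E\,\mathcal E(D,\varrho)$ by at most $2h\|\varrho\|_{\R^d}\|\nabla\varrho\|_{\R^d}$. Therefore
\begin{equation}\label{h3}
\E\|\pi^\ep\|^2_{D\setminus D_h}\le Ch^3\qquad\text{for all }h\ge\ep .
\end{equation}

Next test (\ref{test}) with $\eta^2w^\ep$, where $\eta=\exp(-|x_d-\psi(x')|/h)$. We have $|\nabla\eta|\le C\eta/h$ and $\pi^\ep\dv w^\ep=\pi^\ep(\varrho-\pi^\ep)\le\varrho^2/4$. If $h/\ep$ exceeds a fixed constant, Lemma \ref{Poin} lets us absorb the terms containing $\eta w^\ep$. We obtain
\[ \int\eta^2\big(|w^\ep|^2+\ep^2|\nabla w^\ep|^2\big)\le Ch^{-2}\int\eta^2|\pi^\ep|^2+C\int\eta^2\varrho^2 . \]
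By (\ref{h3}), the expectation of the right-hand side is at most $Ch^{-2}\sum_{k\ge1}e^{-2k}(kh)^3+Ch\le Ch$. This proves (\ref{ann}) for such $h$. The remaining values of $h$ follow by monotonicity of the domain of integration.

Finally, $\av{\pi^\ep}$ is bounded in $H^1(\R^d)$ by (\ref{P2}). By Lemma \ref{Kconst} and the ergodic theorem, almost surely every limit $Q$ lies in $H^1_0(D)$ and solves $-\dv(K\nabla Q)+\theta Q=\theta\varrho$, where $\theta>0$ is the porosity. This solution is unique, smooth and positive. Hopf's lemma gives $W\cdot\nu>0$.
\end{proof}

\subsection{The boundary values of the limit pressure}

Let $G$ be $\Omega_2$ or a half-space, and now let $\delta(x)=\dist(x,\R^d\setminus G)$. Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\chi_h=\chi(\delta/h)$, $A_h=\{h<\delta<2h\}$ and $N_0=400\Lambda$. The flux of a field $J$ through the layer $A_h$, with weight $\zeta$, is
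\[ \Phi_h(J;\zeta)=-\int\zeta\,J\cdot\nabla\chi_h . \]
With two pairs $(u,p)$ and $(w,\pi)$ we associate the field of Green's formula,
\begin{equation}\label{Jdef}
J=pw-\pi u-\ep^2\sum_i\big(w_i\nabla u_i-u_i\nabla w_i\big),
\end{equation}
extended by zero to the solid.

\begin{lemma}\label{flux}
Fix a realization as in Lemma \ref{Kconst}, a ball $V$ centred on $\partial G$ and a sequence $\ep\to0$. Consider two pairs depending on $\ep$, with the following properties.
\begin{itemize}
\item[(i)] $(u,p)$ is defined near $\overline G$ and is a homogeneous solution in $G$ for the solid $\ep S[\ep^{-1}G]$. It satisfies $H\le C$ in $G$, and $\av p\to P$ locally uniformly in $G$.
\item[(ii)] $(w,\pi)$ solves $-\ep^2\Delta w+\nabla\pi=0$ in $V$ for the solid $\ep S[\R^d]$, with $\pi=0$ outside $G$ and $\ep\|\nabla w\|_V+\|\dv w\|_{V\cap G}\le C$. Moreover $\av\pi\rightharpoonup Q$ in $H^1_{loc}(V)$, and $Q$ is smooth in $V\cap\overline G$.
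\end{itemize}
Let $P^*$ be the nontangential limit of $P$, and let $W=-K\nabla Q$. Then, for $\zeta\in C_c^\infty(V)$ and fixed $N\ge N_0$,
\begin{equation}\label{fluxlim}
\Phi_{N\ep}(J;\zeta)\to\int_{\partial G}\zeta P^*\,W\cdot\nu\,dS,\qquad \Phi_{N\ep}(w;\zeta)\to\int_{\partial G}\zeta\,W\cdot\nu\,dS .
\end{equation}
The bounds in (i) and (ii) alone imply, for small $h\ge N_0\ep$,
\begin{equation}\label{fluxdiff}
|\Phi_{N_0\ep}(J;\zeta)-\Phi_h(J;\zeta)|\le Ch^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The two solids coincide in $\{\delta>\ep\}$. Testing each equation with a cut-off multiple of the other velocity shows that $\dv J=p\dv w$ in $V\cap\{\delta>\ep\}$, in the sense of distributions. Let $A=A_h\cap\supp\zeta$. By (\ref{I1}),
\[ \|p\|_A\le Ch^{1/2},\qquad \|u\|_A+\ep\|\nabla u\|_A\le Ch^{-1/2}. \]
By Lemma \ref{Poin} and the argument for (\ref{layer}),
\[ \|w\|_A+\ep\|\nabla w\|_A\le C,\qquad \|\pi\|_A\le Ch . \]
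Hence $\int_A(|J|+|\dv J|)\le Ch^{1/2}$. Sum over dyadic layers and integrate the divergence of $\zeta(\chi_{N_0\ep}-\chi_h)J$. This gives (\ref{fluxdiff}).

For fixed $h$, the pressures converge strongly on $A$ and the velocities weakly. The last term of (\ref{Jdef}) tends to zero in $L^1(A)$. By Lemma \ref{Kconst}, $\Phi_h(J;\zeta)\to\Phi_h(PW+QK\nabla P;\zeta)$. Now let $h\to0$. We have $|Q|\le C\delta$. Since $K$ is constant, $\delta|\nabla P|$ is bounded, and it tends to zero along the normal at each point where $P^*$ exists. Dominated convergence and (\ref{fluxdiff}) give the first limit in (\ref{fluxlim}). The second is the case $(u,p)=(0,1)$.
\end{proof}

\subsection{Stabilization of the boundary layer pressure}

\begin{proposition}\label{stab}
Let $\nu$ be an ergodic direction and $\HH=\{y\cdot\nu<0\}$. There is a deterministic vector $\bar a(\nu)$ such that, for every $\xi\in\R^d$ and every compact $X\subset\HH$, the solution of (\ref{bl}) satisfies
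\[ \sup_{x\in X}\big|\av{\omega^{bl}}(tx)-\bar a(\nu)\cdot\xi\big|\to0\quad\text{in probability as }t\to\infty . \]
\end{proposition}

\begin{proof}
Choose coordinates with $\nu=e_d$.

\emph{Step 1: a stationary test flow.} Take $D=\HH$ in Proposition \ref{Rellich}. Choose $\phi\in C_c^\infty(\R^{d-1})$ with $\int_{\partial\HH}\phi\,W\cdot\nu=1$. We average over translations, as in the two-scale convergence in the mean of \cite{BMW}. Identifying $x'$ with $(x',0)$, put
\[ (\tilde w^\ep,\tilde\pi^\ep)(y;\mathcal S)=\int_{\R^{d-1}}\phi(x')\,\big(w^\ep,\ep^{-1}\pi^\ep\big)\big(x'+\ep y;\ \mathcal S+x'/\ep\big)\,dx' . \]
For each $x'$, the integrand solves the unforced momentum equation at unit scale, for the solid $S[\R^d]$. So the same is true of $(\tilde w^\ep,\tilde\pi^\ep)$. Moreover $\tilde\pi^\ep=0$ outside $\HH$, and $\dv\tilde w^\ep=-\ep^2\tilde\pi^\ep$ on any given bounded subset of $\HH$ once $\ep$ is small. The Cauchy--Schwarz inequality, stationarity and (\ref{ann}) with $h=\ep t$ give
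\begin{equation}\label{tilde}
\E\int_{B_t}\big(t^{-2}|\tilde\pi^\ep|^2+|\tilde w^\ep|^2+|\nabla\tilde w^\ep|^2\big)\le Ct^d\|\phi\|_{L^2}^2\qquad\text{for }t\ge1 .
\end{equation}
Let $(\tilde w,\tilde\pi)$ be a weak limit along a subsequence in $L^2(\mathbb P;H^1_{loc}\times L^2_{loc})$. The above conditions are linear and closed, so they pass to the limit. Thus, almost surely, $-\Delta\tilde w+\nabla\tilde\pi=0$ in the fluid, $\dv\tilde w=0$ in $\HH$ and $\tilde\pi=0$ outside $\HH$. The bound (\ref{tilde}) persists.

Translating both $y$ and $\mathcal S$ by $z'\in\R^{d-1}$ replaces $\phi$ by $\phi(\cdot-\ep z')$. By (\ref{tilde}) this does not change the limit. So $(\tilde w,\tilde\pi)$ is stationary along $\partial\HH$. Finally,
\[ -\E\int_\R\tilde w^\ep(y',y_d)\cdot\nabla\chi_{N_0}\,dy_d=\E\,\Phi_{N_0\ep}\big(w^\ep;\phi(\cdot-\ep y')\big)\to1 . \]
Here we used (\ref{fluxlim}), and the bound $\E|\Phi_{N_0\ep}(w^\ep;\phi)|^2\le C\|\phi\|_{L^2}^2$ which follows from (\ref{ann}). Hence $\tilde w$ has mean flux $1$.

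\emph{Step 2: the large-scale limit.} Put $\ep=1/t$ and
\[ (u,p)(x)=(\ep^{-1}\beta^{bl},\omega^{bl})(x/\ep),\qquad (w,\pi)(x)=(\tilde w,\ep\tilde\pi)(x/\ep). \]
The field (\ref{Jdef}) has the form $J(x)=\tilde J(x/\ep)$, where $\tilde J$ does not depend on $\ep$. It is stationary along $\partial\HH$ and locally integrable in expectation. Let $j=-\E\int_\R\tilde J\cdot\nabla\chi_{N_0}\,dy_d$. This number is linear in $\xi$, and we write $j=\bar a(\nu)\cdot\xi$. By the ergodic theorem on $\partial\HH$, almost surely and for all $\zeta\in C_c^\infty(\R^d)$,
\begin{equation}\label{erg}
\Phi_{N_0\ep}(J;\zeta)\to j\int_{\partial\HH}\zeta\,dS,\qquad \Phi_{N_0\ep}(w;\zeta)\to\int_{\partial\HH}\zeta\,dS .
\end{equation}
Let $Y_\ep=\ep^2\int e^{-|x|}|\nabla w|^2dx$. By (\ref{tilde}), $\E Y_\ep\le C$.

Fix a realization for which (\ref{erg}) and Lemma \ref{Kconst} hold, and a sequence along which $Y_\ep$ is bounded. By (\ref{I2}) and (\ref{P2}), Lemma \ref{flux} applies along a subsequence, in every ball centred on $\partial\HH$. Indeed, the limit $Q$ solves $\dv(K\nabla Q)=0$ in $\HH$ with zero trace, so it is smooth in $\overline\HH$. Comparing (\ref{fluxlim}) with (\ref{erg}), we find $W\cdot\nu=1$ and then $P^*=j$. As $P$ is a bounded solution of $\dv(K\nabla P)=0$ in $\HH$, it equals $j$ everywhere.

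It follows that, for each $k$, $1_{\{Y_\ep\le k\}}\sup_X|\av p-j|\to0$ almost surely. Since $\mathbb P(Y_\ep>k)\le C/k$, the proof is complete.
\end{proof}

\subsection{Justification of the law on a curved interface}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $\xi\in\R^d$ and let $(u,p)=(\beta^\ep[\xi],\omega^\ep[\xi])$. Put $b(x)=\bar a(\nu(x))\cdot\xi$, which by (R2) is defined for a.e.\ $x\in\Sigma$. By Lemma \ref{BLlemma} and Proposition \ref{stab},
\[ b(x)=\lim_{N\to\infty}\lim_{\ep\to0}\E\,\av p(x-N\ep\nu(x)), \]
so $b$ is bounded and measurable.

\emph{Step 1: the pressure at depth $h=N\ep$.} For $N\ge N_0$ and $x\in\Sigma$, put
\[ Z_{N,\ep}(x)=\sup\big\{|\av p(y)-b(x)|+s(y):\ y\in B_{5h}(x),\ \delta(y)\ge h/2\big\}. \]
This quantity is bounded by (\ref{B1}), and the term $s(y)$ is at most $CN^{-\alpha}$ by (\ref{I2}). By stationarity, its law does not change if the medium is built from the grains $x+\ep\mathcal S$. Lemma \ref{BLlemma} and Proposition \ref{stab} then give
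\[ \lim_{N\to\infty}\limsup_{\ep\to0}\E Z_{N,\ep}(x)^2=0\qquad\text{for a.e. }x\in\Sigma . \]
Apply (\ref{I1}) to $(u,p-b(x))$ on balls of radius $h/2$ centred in $A_h\cap B_{4h}(x)$. This gives
\[ \int_{A_h\cap B_{4h}(x)}\big(|p-b(x)|^2+h^2|u|^2+h^2\ep^2|\nabla u|^2\big)\le Ch^dZ_{N,\ep}(x)^2 . \]
Let $\tilde b\in C^\infty(\R^d)$. Integrating over $x\in\Sigma$ and using Fatou's lemma, we obtain
\begin{equation}\label{depth}
\limsup_{N\to\infty}\limsup_{\ep\to0}\frac1h\,\E\int_{A_h}\big(|p-\tilde b|^2+h^2|u|^2+h^2\ep^2|\nabla u|^2\big)\le C\|b-\tilde b\|_\Sigma^2 .
\end{equation}

\emph{Step 2: the flux.} Cover $\Sigma$ by finitely many balls $V$ centred on it, in each of which $\Omega_2$ coincides, in suitable coordinates, with a domain $D$ as in Proposition \ref{Rellich}. Let $J$ be the field (\ref{Jdef}) for $(u,p)$ and $(w^\ep,\pi^\ep)$, and let $\zeta\in C_c^\infty(V)$. Since $\ep\le h$,
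\[ |J-\tilde b\,w^\ep|\le\big(|p-\tilde b|+h|u|+h\ep|\nabla u|\big)\big(h^{-1}|\pi^\ep|+|w^\ep|+\ep|\nabla w^\ep|\big). \]
The Cauchy--Schwarz inequality, (\ref{ann}) and (\ref{depth}) give
\[ \limsup_{N\to\infty}\limsup_{\ep\to0}\E\big|\Phi_{N\ep}(J;\zeta)-\Phi_{N\ep}(w^\ep;\zeta\tilde b)\big|\le C\|b-\tilde b\|_\Sigma . \]
By (\ref{fluxdiff}), $\Phi_{N\ep}(J;\zeta)$ may be replaced here by $\Phi_{N_0\ep}(J;\zeta)$. By (\ref{fluxlim}), $\Phi_{N\ep}(w^\ep;\zeta\tilde b)\to\int_\Sigma\zeta\tilde b\,W\cdot\nu\,dS$ almost surely. Letting $\tilde b\to b$ in $L^2(\Sigma)$, we conclude that
\begin{equation}\label{prob1}
\Phi_{N_0\ep}(J;\zeta)\to\int_\Sigma\zeta\,b\,W\cdot\nu\,dS\qquad\text{in probability}.
\end{equation}

\emph{Step 3: the slip.} Let $\bar M(\nu)\xi$ be the expectation of the mean of $\beta^{bl}$ over $\partial\HH\cap B_1$. The mean of $\ep u$ over $\Sigma\cap B_{N\ep}(x)$ is bounded. By Lemma \ref{BLlemma} it converges in law, as $\ep\to0$, to the mean of $\beta^{bl}$ over $\partial\HH\cap B_N$. For a.e.\ $x$, the latter tends to $\bar M(\nu(x))\xi$ as $N\to\infty$, by the ergodic theorem. Integrating in $x$, we get for $\zeta\in C(\Sigma)$
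\begin{equation}\label{prob2}
\int_\Sigma\zeta\,\ep u\,dS\to\int_\Sigma\zeta\,\bar M(\nu)\xi\,dS\qquad\text{in probability}.
\end{equation}

\emph{Step 4: conclusion.} Every sequence $\ep\to0$ has a subsequence along which (\ref{prob1}) and (\ref{prob2}) hold almost surely, for $\xi=e_1,\dots,e_d$, for all the balls $V$, and for countable dense sets of weights $\zeta$. Fix a realization for which this holds, together with the almost sure statements of Lemma \ref{Kconst} and Proposition \ref{Rellich}.

Take any further subsequence as in the proof of Theorem \ref{T2}. Its permeability is the constant $K$, so $\mu$ and $dS$ have the same null sets. By (\ref{prob2}), $M=\bar M(\nu)$. By Section \ref{SJ}, $\av p\to\Pi\xi$, whose nontangential limit is $a\cdot\xi$. Comparing (\ref{fluxlim}) with (\ref{prob1}) and using $W\cdot\nu>0$, we find $a=\bar a(\nu)$. Thus $\cc=\bar\cc(\nu)$, where $\bar\cc(\nu)=\bar a(\nu)+\nu$. The coefficients do not depend on the further subsequence, so the convergences hold along the whole subsequence.
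\end{proof}

\section{Appendix 1: Classical results on the Stokes system and on scalar elliptic equations}

\textbf{(A1) The Poisson kernel} (\cite{Odq} for $d=3$, and the Green's matrix estimates of \cite{Sol} in general). If $u\in H^1(\Omega_1)^d$ solves the unforced Stokes system in the bounded smooth domain $\Omega_1$, then
\[ u(x)=\int_{\partial\Omega_1}\mathcal P(x,y)u(y)\,dS(y),\qquad |\mathcal P(x,y)|\le C\,\frac{\dist(x,\partial\Omega_1)}{|x-y|^d}, \]
with $\mathcal P$ continuous on $\Omega_1\times\partial\Omega_1$. The same formula defines the solution for boundary data of zero total flux which are in $L^2$ or are measures. By the kernel bound, the Poisson integral of $\phi$ has norm at most $Ch^{1/2}\|\phi\|_{\partial\Omega_1}$ in $L^2$ of the boundary strip of width $h$. Hence the Poisson integral is compact from $L^2(\partial\Omega_1)^d$ to $L^2(\Omega_1)^d$.

\medskip\noindent
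\textbf{(A2) The pressure estimate} \cite[Chapters III and IV]{Gal}. If $-\Delta u+\nabla p=0$ in a bounded Lipschitz domain $V$, and $\bar p$ is the mean of $p$ over a ball $B\subset V$, then $\|p-\bar p\|_V\le C\|\nabla u\|_V$. If $V$ is star-shaped with respect to $B$, then $C$ depends only on $d$ and on the ratio of the diameters of $V$ and $B$. The same reference contains the estimates for derivatives of Stokes flows in the interior and at a flat no-slip boundary.

\medskip\noindent
\textbf{(A3) Scalar equations} \cite[Chapter 8]{GT}. Let $K$ be measurable, bounded and uniformly elliptic. Solutions of $\dv(K\nabla P)=0$ satisfy H\"older estimates in the interior, and up to a smooth part of the boundary on which they have zero trace. Nonnegative solutions satisfy Harnack's inequality. For balls and half-balls the exponent and the constants depend only on $d$ and the ellipticity. H\"older continuity persists if the right-hand side is the divergence of a bounded field.

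\medskip\noindent
\textbf{(A4) Fatou's theorem} (\cite{CFMS}, \cite[Chapter 1]{Ken}). Let $K$ also be symmetric. The solution of $\dv(K\nabla P)=0$ in $\Omega_2$ with continuous boundary values $\phi$ is $\hat\phi(x)=\int_\Sigma\phi\,d\mu^x$. The probability measures $\mu^x$ are mutually absolutely continuous, and $\mu$ denotes any one of them. Every bounded solution $P$ has a nontangential limit $P^*$ $\mu$-a.e., and $P(x)=\int_\Sigma P^*d\mu^x$. For constant $K$ this is the classical theorem of Fatou, which also holds in a half-space.

\section{Appendix 2: Permeability and Navier's boundary layer of a random medium}

The first lemma is Darcy's law for random media, due to Beliaev and Kozlov \cite{BK}. We include a proof under our hypotheses.

\begin{lemma}\label{Kconst}
There is a deterministic constant matrix $K$ such that, for almost every realization, all limits (\ref{lim}) of bounded sequences for the solids $\ep S[\R^d]$ satisfy $U=K(g-\nabla P)$.
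\end{lemma}

\begin{proof}
By (R2) the law is ergodic. Consider the stationary vector fields which satisfy the no-slip condition on $S[\R^d]$ and have finite norm $(\E|\nabla w|^2)^{1/2}$. By Lemma \ref{Poin} they form a Hilbert space, on which $\E|w|^2\le C\E|\nabla w|^2$. For $\xi\in\R^d$ and $n\ge1$, the Lax--Milgram lemma gives $w_n$ with
\[ \E\big[\nabla w_n:\nabla\varphi+n\dv w_n\dv\varphi\big]=\xi\cdot\E\varphi \]
for all $\varphi$ in this space. Then $\E|\nabla w_n|^2+n\E|\dv w_n|^2\le C$. Put $q_n=-n\dv w_n$. Testing with integrals over all translates of compactly supported random test fields shows that, almost surely, $-\Delta w_n+\nabla q_n=\xi$ in the fluid. By stationarity, $\E\nabla\av{q_n}=0$.

By (\ref{P1}), $q_n-\av{q_n}(0)$ is bounded in $L^2(\mathbb P;L^2_{loc})$. A weak limit $(w,q)$ solves the same equation with $\dv w=0$. The fields $w$ and $\nabla\av q$ are stationary and square integrable, and $\E\nabla\av q=0$. By the ergodic theorem, almost surely $(w(x/\ep),\ep q(x/\ep))$ is a bounded sequence after constants are subtracted from the pressures. Its force is $\xi$, and its limits are $U=\E w$ and $\nabla P=0$. So every matrix given by Proposition \ref{Darcy} satisfies $K(x)\xi=\E w$ a.e.
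\end{proof}

Let $\nu$ be a unit vector, $\HH=\{y\cdot\nu<0\}$ and $\xi\in\R^d$. For the $1$-medium $(S[\HH],\HH)$, Navier's boundary layer is the solution of
\begin{equation}\label{bl}
\begin{gathered}
-\Delta\beta^{bl}+\nabla\omega^{bl}=\xi\,dS|_{\partial\HH},\qquad \dv\beta^{bl}=0\quad\text{in }\R^d\setminus S[\HH],\\
\sup_{y\in\R^d}\int_{B_1(y)}\big(|\beta^{bl}|^2+|\nabla\beta^{bl}|^2+|\omega^{bl}|^2\big)<\infty,\qquad \omega^{bl}\to0\ \text{ as }y\cdot\nu\to+\infty,
\end{gathered}
\end{equation}
with no slip on $S[\HH]$. For a periodic bed this is the boundary layer of \cite{JM96,JM00}, up to a sign and an additive constant in the pressure.

\begin{lemma}\label{BLlemma}
Almost surely, (\ref{bl}) has a unique solution. It is stationary along $\partial\HH$, and the supremum in (\ref{bl}) is at most $C|\xi|^2$. Let $x\in\Sigma$ with $\nu(x)=\nu$, and build the medium in $\Omega_2$ from the grains $x+\ep\mathcal S$. Then, almost surely,
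\[ \big(\ep\beta^\ep[\xi],\omega^\ep[\xi]\big)(x+\ep\,\cdot)\rightharpoonup(\beta^{bl},\omega^{bl})\qquad\text{in }H^1_{loc}\times L^2_{loc}, \]
and the averaged pressures converge locally uniformly.
\end{lemma}

\begin{proof}
The difference of two solutions is a homogeneous solution in $\R^d$. Lemma \ref{Cacc}(ii) gives $E(0,R)\le CR^{d-2}$ for large $R$. By Proposition \ref{decay}, $E(0,r)\le Cr^{d-2+2\alpha}R^{-2\alpha}$, which tends to zero as $R\to\infty$. So the velocities agree. The fluid is connected by (H1) and (H2), so the pressures differ by a constant, which must be zero. This proves uniqueness, and stationarity follows from it.

Every unit vector is the normal at some point $x\in\Sigma$. Consider the set of numbers $t$ such that, with positive probability, the maximum of $y\cdot\nu$ over some grain equals $t$. This set is countable and translation invariant, hence empty. So almost surely no grain has maximum $0$. For such a realization, $S[\ep^{-1}(\Omega_2-x)]$ coincides with $S[\HH]$ on any given bounded set once $\ep$ is small.

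By (\ref{B1}), (\ref{B2}) and Lemmas \ref{Poin} and \ref{locp}, the rescaled solutions are bounded on unit balls, uniformly in $\ep$. Every weak limit solves (\ref{bl}), and the decay of the pressure comes from (\ref{B2}). This proves existence, and uniqueness gives convergence of the whole family. Weak convergence of the pressures on a fixed fluid set implies locally uniform convergence of their averages.
\end{proof}

\end{document}
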